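\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{CL}{$C^r$ Closing Lemma Problem}
\newtheorem*{theoremA}{Theorem \ref{thm:A}}
\newtheorem*{theoremB}{Theorem \ref{thm:B}}
\newtheorem*{theoremC}{Theorem \ref{thm:C}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\begin{document}

\title[The Closing Lemma fails for non-integer $r$]{The $C^r$ Closing Lemma fails on the torus \\ for every non-integer $r>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Pugh's $C^1$ Closing Lemma does not extend to any H\"older class $C^{k,\alpha}$ with $k\geq 1$ and $0<\alpha\leq 1$. We construct a $C^{k,\alpha}$ vector field on the $2$-dimensional torus, $C^\infty$ except at one point, with a non-trivially recurrent orbit that no $C^{k,\alpha}$-small perturbation can close. It follows that, for every non-integer $r>1$, the $C^r$ Closing Lemma for vector fields is false on every closed manifold that admits non-trivial recurrence. The classical case of integer $r\geq 2$ is not settled: there our example has bounded derivatives of order $r$, but they are discontinuous at one point.

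The main step is a rigidity property of the golden mean rotation when its orbits must pass through a self-similar sequence of combs.
\end{abstract}

\maketitle

\section{Introduction}

Whether a recurrent orbit can be made periodic by a small perturbation is one of the oldest questions in dynamics, and its version for diffeomorphisms is the tenth problem on Smale's list \cite{Smale}. The answer may depend on how perturbations are measured. For an integer $k\geq 1$ and $0<\alpha\leq 1$, let $\mathfrak{X}^{k,\alpha}(M)$ be the space of $C^k$ vector fields on a closed manifold $M$ whose $k$th derivatives are $\alpha$-H\"older. It carries the usual norm $\|\cdot\|_{k,\alpha}$, the sum of the $C^k$ norm and the H\"older constant of the $k$th derivatives. When $r=k+\alpha$ is not an integer, $C^r$ means $C^{k,\alpha}$.

\begin{CL}
Let $r\geq 1$, and let $p$ be a non-trivially recurrent point of a $C^r$ vector field $X$ on a closed manifold. Is $X$ a $C^r$ limit of vector fields for which $p$ lies on a closed orbit?
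\end{CL}

Pugh \cite{Pugh} proved that the answer is yes for $r=1$. Below this regularity, de Faria, Hazard and Tresser \cite{FHT} have closing lemmas for H\"older and Sobolev homeomorphisms. Above it, the known results concern special classes of systems. They include the positive results of Asaoka and Irie \cite{AsaokaIrie} for Hamiltonian diffeomorphisms of surfaces and of Gan and Shi \cite{GanShi} for partially hyperbolic diffeomorphisms with one-dimensional centre, and the counterexamples of Herman \cite{Herman} within the class of Hamiltonian flows. See \cite{AnosovZhuzhoma} for a survey.

On surfaces, Gutierrez proved $C^r$ closing for vector fields with finitely many singularities when the rotation number on $\mathbb{T}^2$ has unbounded type \cite{GutierrezTorus}, and for almost every combinatorial type on orientable surfaces \cite{GutierrezSurfaces}. Gutierrez and Pires \cite{GutierrezPires} treated flows with a contraction property. Lloyd \cite{Lloyd} treated rotation numbers of bounded type on $\mathbb{T}^2$, assuming that the singularities are hyperbolic and that the divergence vanishes at the saddles.

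The negative results on surfaces all restrict the perturbation. Carroll \cite{Carroll} gave flows on $\mathbb{T}^2$ that cannot be closed by $C^2$-small twist perturbations. The closest precedent for our work is the example of Gutierrez \cite{GutierrezCounterexample}, which cannot be closed by perturbations that are small in the Whitney $C^2$ topology of a \emph{punctured} torus. Such perturbations can be required to decay as fast as one likes at the puncture. As far as we know, no recurrent orbit on a compact surface has been shown to resist all small perturbations in a $C^r$ topology with $r>1$. We construct such orbits for every non-integer $r$.

From Gutierrez and Carroll we take the idea of using sinks to absorb the orbits that a perturbation displaces. In Section \ref{combs} we arrange the absorbing intervals in `combs', one at each level of the renormalisation of the golden mean rotation. We show that an orbit which survives the comb of one level is forced to visit the next, and that this persists under errors that are small in $C^{1,\alpha}$ at every level. Such an orbit cannot be periodic.

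In Section \ref{field} we realise the combs along a self-similar channel converging to a singularity. On a compact surface a perturbation need not vanish at the singularity, and then it overwhelms the vector field nearby. We bend the channel so that the Taylor polynomial of any such perturbation pushes the incoming orbits into a sink before they reach the overwhelmed region.

\begin{theoremA}
Let $k\geq 1$ and $0<\alpha\leq 1$. There is a vector field $X\in\mathfrak{X}^{k,\alpha}(\mathbb{T}^2)$, of class $C^\infty$ except at one point, with a non-trivially recurrent point $p$ and the following property.

\noindent For some neighbourhood $U$ of $p$ and some $\epsilon>0$, no vector field $Y$ with $\|Y-X\|_{k,\alpha}<\epsilon$ has a closed orbit meeting $U$.
\end{theoremA}

In Section \ref{closing} we deduce a complete answer to the problem for non-integer $r$.

\begin{theoremB}
Let $r>1$ be a non-integer and let $M$ be a closed connected manifold of positive dimension.

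\noindent Then the $C^r$ Closing Lemma is false on $M$, unless $M$ is the circle, the $2$-sphere, the projective plane or the Klein bottle, where there are no non-trivially recurrent points.
\end{theoremB}

For integer $r$ the construction gives the following.

\begin{theoremC}
Let $r\geq 2$ be an integer. There are a point $p\in\mathbb{T}^2$, a neighbourhood $U$ of $p$ and $\epsilon>0$ such that the following hold.
\begin{itemize}
\item[(a)] The point $p$ is non-trivially recurrent for a $C^{r-1}$ vector field $X$ which, away from one point, is $C^\infty$ with bounded derivatives of order $r$. Its orbit can be closed by arbitrarily $C^s$-small perturbations for every $s<r$. However, if $Z$ is a $C^r$ vector field with $\|Z\|_{C^r}<\epsilon$, then no closed orbit of $X+Z$ meets $U$.
\item[(b)] There is a $C^r$-bounded sequence of $C^\infty$ vector fields $X_n$, all equal to $X$ on $U$, such that the $X_n$-orbit of $p$ leaves $U$ and returns at a distance from $p$ tending to zero. However, if $\|Y-X_n\|_{C^r}<\epsilon$, then no closed orbit of $Y$ meets $U$.
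\end{itemize}
\end{theoremC}

Theorem \ref{thm:C} does not decide the problem for integer $r\geq 2$, because $X$ fails to be $C^r$ at one point. The remark at the end of the paper explains why our method needs this. Part (b) does show that a $C^r$ Closing Lemma on the torus, if true, cannot be uniform on $C^r$-bounded sets of vector fields.

\section{Combs and circuits}\label{combs}

Let $\gamma=(\sqrt5-1)/2$, and put
$$
I_1=[0,\gamma),\quad I_2=[\gamma,1),\qquad T_1(x)=x+\gamma^2,\quad T_2(x)=x-\gamma .
$$
The map $T$ of $[0,1)$ that equals $T_a$ on $I_a$ is the rotation by $\gamma^2$. Its first return map to $[0,\gamma^2)$ is $x\mapsto\gamma^2T(x/\gamma^2)$, with itinerary $112$ on $\gamma^2I_1$ and $12$ on $\gamma^2I_2$. We apply this three times and put $\delta=\gamma^6$. The interval $\delta I_a$ first returns to $[0,\delta)$ at time $h_a$, where $h_1=21$ and $h_2=13$, and $T^{h_a}(\delta x)=\delta T(x)$ for $x\in I_a$. The \emph{floors}
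$$
I_{a,j}=T^j(\delta I_a),\qquad a\in\{1,2\},\quad 0\leq j<h_a,
$$
partition $[0,1)$. Define $\ell(a,j)\in\{1,2\}$ by $I_{a,j}\subset I_{\ell(a,j)}$. The numbers $\mathsf{M}_{ai}=\#\{j:\ell(a,j)=i\}$ form the hyperbolic matrix
$$
\mathsf{M}=\begin{pmatrix}13&8\\8&5\end{pmatrix}.
$$
The bottom floors $I_{1,0},I_{2,0}$ make up $[0,\delta)$, and the top floors $I_{2,h_2-1},I_{1,h_1-1}$ make up $[\gamma,\gamma+\delta)$, in these orders. We call the remaining floors \emph{inner}. For each $a$ there are at least three inner floors $I_{a,j}$ in $I_1$, and at least three in $I_2$.

Let $f_{a,j}$ be the left endpoint of $I_{a,j}$ if this floor is inner, and put $f_{a,0}=0$ and $f_{a,h_a-1}=\gamma$. Let $F\subset\mathbb{Q}(\gamma)$ be the set of all the $f_{a,j}$, and let $F_a=F\cap I_a$. We fix
$$
c=10^{-3},\qquad J=[-1,2].
$$
Every floor is longer than $20c$. So the points of $F\cup\{1\}$ are more than $20c$ apart, as are those of $T(F)\cup\{1\}$. For $S\subset\mathbb{R}$ we write $S^{(\rho)}=S+[-\rho,\rho]$.

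To the inner floors we assign algebraically independent numbers $\mu_{a,j}\in[1,2]$, and to the top and bottom floors we assign $\mu_{a,j}=1$. The matrix
$$
\mathsf{M}'_{ai}=\sum_{j\,:\,\ell(a,j)=i}\mu_{a,j}^{-1}
$$
is invertible, since its determinant is a rational function of the inner $\mu_{a,j}$, with integer coefficients, that takes the value $\det\mathsf{M}=1$ when they all equal $1$.

Given $0<\sigma\leq c$, define affine maps of slope $\sigma\mu_{a,j}$ by
$$
\psi_{a,j}(y)=\begin{cases} f_{a,j}+\sigma\mu_{a,j}\,y & \text{if } j<h_a-1,\\ \gamma+\sigma T_a(y) & \text{if } j=h_a-1,\end{cases}
\qquad
\varphi_{a,j}=T_{\ell(a,j)}\circ\psi_{a,j}.
$$
In particular $\psi_{a,0}(y)=\sigma y$ and $\varphi_{a,h_a-1}(y)=\sigma T_a(y)$. For $0<\rho\leq c$, the components of the sets $\varphi_{a,j}(F_a^{(\rho)})$ are called \emph{teeth}. Their union is the \emph{comb} $W_\rho\cup\Delta_\rho$, where
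$$
W_\rho=\bigcup_a\bigcup_{j<h_a-1}\varphi_{a,j}(F_a^{(\rho)}),\qquad
\Delta_\rho=\bigcup_a\varphi_{a,h_a-1}(F_a^{(\rho)})=\sigma\cdot T(F)^{(\rho)}.
$$
Note that
\begin{equation}\label{near}
|\psi_{a,j}(y)-f_{a,j}|=|\varphi_{a,j}(y)-T(f_{a,j})|\leq 2\sigma\qquad\text{for } y\in F_a^{(c)}.
\end{equation}
Let $G_{a,j}=\psi_{a,j+1}\circ\varphi_{a,j}^{-1}$, and let $G:W_c\to\mathbb{R}$ be equal to $G_{a,j}$ on $\varphi_{a,j}(F_a^{(c)})$.

\begin{lem}\label{lem:order}
The teeth of $W_c\cup\Delta_c$ are pairwise disjoint, the map $G$ is increasing, and both $W_c$ and $G(W_c)$ lie in $[10c,1]$.
\end{lem}
\begin{proof}
By (\ref{near}), teeth with different $f_{a,j}$ are disjoint. The only floors that share a point $f_{a,j}$ are the two bottom floors and the two top floors. Their teeth are disjoint because the points of $F$, and those of $T(F)$, are more than $20c$ apart.

For $j<h_a-1$, the point $T(f_{a,j})$ is the left endpoint of $I_{a,j+1}$, with one exception: $I_{2,1}$ shares the point $\gamma^2$ with its left neighbour $I_{1,1}$. Since $F_1^{(c)}$ lies to the left of $F_2^{(c)}$, the sets $\varphi_{a,j}(F_a^{(c)})$ are ordered like the floors $I_{a,j+1}$. Similarly $f_{a,j+1}$ is the left endpoint of $I_{a,j+1}$, except that $I_{1,h_1-1}$ shares $\gamma$ with its left neighbour $I_{2,h_2-1}$. Since $T_2(F_2^{(c)})$ lies to the left of $T_1(F_1^{(c)})$, the sets $\psi_{a,j+1}(F_a^{(c)})$ are also ordered like the floors $I_{a,j+1}$. Hence $G$ is increasing. The last assertion follows from (\ref{near}).
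\end{proof}

A \emph{pair} $H=(H_1,H_2)$ consists of two maps $J\to\mathbb{R}$. It acts on $F^{(c)}$ by $H(y)=H_a(y)$ for $y\in F_a^{(c)}$. We write $\mathbf{T}=(T_1,T_2)$, and $\|H-\mathbf{T}\|$ for the uniform distance on $J$.

In the next section the flow will have a cross-section at each level $n\geq 0$, where orbits `arrive' and `depart'. An orbit departing from level $0$ at $y$ arrives at level $0$ at $\mathbf{T}(y)$. An orbit arriving at level $n$ at $x\in W_c$ departs from that level at $G(x)$, whereas if $x\in\Delta_c$ it goes on to arrive at level $n+1$ at $x/\sigma$. An orbit departing from level $n+1$ at $y$ next departs from level $n$ at $\sigma y$. The following definition describes an orbit of a perturbed flow that visits only finitely many levels.

Fix $\sigma\leq\tau\leq c$. An \emph{$\eta$-circuit of depth $N\geq 0$} consists of non-empty sets
$$
A_n\subset W_\tau\cup\Delta_\tau,\qquad B_n\subset F^{(3\sigma)}\qquad(0\leq n\leq N),
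$$
with $A_{N+1}=B_{N+1}=\emptyset$, of numbers $t_1,\ldots,t_N$ satisfying
$$
|t_n|\leq\kappa_n:=\tfrac{c}{4}\,2^{-\alpha(N-n)},
$$
and of maps
$$
b:B_0\to A_0,\quad g_n:A_n\cap W_\tau\to B_n,\quad d_n:A_n\cap\Delta_\tau\to A_{n+1},\quad u_n:B_{n+1}\to B_n.
$$
The \emph{errors} of these maps are
$$
b(y)-\mathbf{T}(y),\quad g_n(x)-G(x),\quad d_n(x)-(x/\sigma-t_{n+1}),\quad u_n(y)-\sigma(y+t_{n+1}),
$$
and we require two things of them.
\begin{itemize}
\item[(C1)] All the errors are at most $\eta$ in absolute value.
\item[(C2)] Each of the following extends to a function on $\mathbb{R}$ with $C^{1,\alpha}$ norm at most $\eta$: the errors of $b$ and $u_n$; the error of $g_n$ on $A_n\cap W_{\tau/4}$; and, if $n<N$ and $\kappa_{n+1}\leq\tau/20$, the error of $d_n$ on $A_n\cap\Delta_{\tau/4}$.
\end{itemize}
Condition (C2) asks for no smoothness near the edges of the teeth, where orbits will pass close to saddle points.

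We analyse circuits by renormalisation. For a pair $H$, and with $\ell=\ell(a,j)$, put
\begin{equation}\label{E}
E_{a,j}(y)=\varphi_{a,j}^{-1}\circ H_{\ell}\circ\psi_{a,j}(y)=y+\frac{(H_\ell-T_\ell)(\psi_{a,j}(y))}{\sigma\mu_{a,j}}.
\end{equation}
If $H$ is differentiable, then $\mathrm{D}E_{a,j}=(\mathrm{D}H_\ell)\circ\psi_{a,j}$. The \emph{renormalised pair} is
\begin{equation}\label{R}
(\mathcal{R}_tH)_a(y)=T_a\circ E_{a,h_a-1}\circ\cdots\circ E_{a,0}(y+t)-t.
\end{equation}
Equivalently, $(\mathcal{R}_tH)_a$ is obtained by applying in turn the maps
\begin{equation}\label{word}
y\mapsto\sigma(y+t),\ \ H_{\ell(a,0)},\ \ G_{a,0},\ \ \ldots,\ \ G_{a,h_a-2},\ \ H_{\ell(a,h_a-1)},\ \ x\mapsto x/\sigma-t.
\end{equation}

We first treat the limiting case without errors. An \emph{exact circuit of depth $N\in\{0,1,\ldots,\infty\}$} consists of non-empty sets $A_n\subset W_\tau\cup\Delta_\tau$ and $B_n\subset F^{(3\sigma)}$ for $n\leq N$, with $A_{N+1}=B_{N+1}=\emptyset$ if $N<\infty$; of numbers $|t_n|\leq c/4$, all zero if $N=\infty$; and of a pair $H^0$ of \emph{affine} maps with $\|H^0-\mathbf{T}\|\leq c$. We require that $H^0(B_0)\subset A_0$ and that
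$$
G(A_n\cap W_\tau)\subset B_n,\quad \sigma^{-1}(A_n\cap\Delta_\tau)-t_{n+1}\subset A_{n+1},\quad \sigma(B_{n+1}+t_{n+1})\subset B_n.
$$

\begin{lem}\label{lem:exact}
There is $\tau_0\in(0,c)$ such that the following holds whenever $\sigma\leq\tau\leq\tau_0$. Every exact circuit has infinite depth. If moreover $(\log\mathrm{D}H^0_1,\log\mathrm{D}H^0_2)$ lies in the expanding eigenspace of $\mathsf{M}$, then $H^0=\mathbf{T}$.
\end{lem}
\begin{proof}
In this proof the implied constants do not depend on $\sigma$, $\tau$ or the circuit. Suppose that $n\leq N$ and that $H=H^n$ is an affine pair with
\begin{equation}\label{hyp}
\|H-\mathbf{T}\|\leq c,\qquad H(B_n)\subset A_n.
\end{equation}
We show that $n<N$, and that $H^{n+1}=\mathcal{R}_{t_{n+1}}H$ satisfies (\ref{hyp}) at level $n+1$.

\emph{Step 1: the circuit climbs a tower.} Let $y\in B_n$ be within $3\sigma$ of $f\in F$. Then $H(y)$ lies in the comb and is within $4c$ of $T(f)$. By (\ref{near}), it lies in $\varphi_{a,j}(F_a^{(\tau)})$ for some $(a,j)$ with $f_{a,j}=f$. If $j<h_a-1$, then $G(H(y))$ is a point of $B_n\cap\psi_{a,j+1}(F_a^{(\tau)})$, and we repeat the argument from this point. An inner floor is determined by its point $f_{a,j}$, so we eventually reach a top floor. Thus $A_n$ meets $\Delta_\tau$, and $n<N$.

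It follows that $B_{n+1}\neq\emptyset$, so $B_n$ contains a point within $3\sigma$ of $0$. Starting the argument from that point, we find one value of $a$ and, for every inner floor $I_{a,j}$, a point
$$
y_j\in\psi_{a,j}(F_a^{(\tau)})\quad\text{with}\quad H(y_j)\in\varphi_{a,j}(F_a^{(\tau)}).
$$

\emph{Step 2: $H$ cannot jump between teeth.} Fix $i\in\{1,2\}$ and let $e=H_i-T_i$. Choose three inner floors $I_{a,j}\subset I_i$, and relabel their data as $y_m,f_m,\mu_m$ for $m=1,2,3$. By Step 1,
$$
e(y_m)=\sigma\mu_m(v_m+\theta_m),\qquad v_m\in F-F,\quad|\theta_m|\leq 2\tau.
$$
Since $e$ is affine, $(y_2-y_3)e(y_1)+(y_3-y_1)e(y_2)+(y_1-y_2)e(y_3)=0$. Dividing by $\sigma$ and using (\ref{near}) gives
$$
(f_2-f_3)v_1\mu_1+(f_3-f_1)v_2\mu_2+(f_1-f_2)v_3\mu_3=O(\tau).
$$
The left side belongs to a finite set that does not depend on $\sigma$ or $\tau$, so it vanishes if $\tau_0$ is small. The $\mu_m$ are linearly independent over $\mathbb{Q}(\gamma)$ and the $f_m$ are distinct. Hence $v_1=v_2=v_3=0$. Thus $|e|\leq 4\sigma\tau$ at two points more than $c$ apart, and so
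\begin{equation}\label{rigid}
\|H-\mathbf{T}\|=O(\sigma\tau).
\end{equation}

\emph{Step 3: the next level.} By (\ref{E}) and (\ref{rigid}), each $E_{a,j}$ moves the points of $[-3,3]$ by $O(\tau)$. Therefore $\|H^{n+1}-\mathbf{T}\|=O(\tau)$, which is at most $c$ for small $\tau_0$.

Let $y\in B_{n+1}$ be within $3\sigma$ of $f\in F_a$, where $a$ is now arbitrary. Put $z_0=y+t_{n+1}$ and $z_{j+1}=E_{a,j}(z_j)$. All these points are within $c$ of $f$, and $\psi_{a,0}(z_0)\in B_n$. If $\psi_{a,j}(z_j)\in B_n$, then
$$
\varphi_{a,j}(z_{j+1})=H(\psi_{a,j}(z_j))\in A_n\cap\varphi_{a,j}(F_a^{(c)}).
$$
For $j<h_a-1$, Lemma \ref{lem:order} shows that this point lies in $W_\tau$ and that $G$ acts on it by $G_{a,j}$. So $\psi_{a,j+1}(z_{j+1})\in B_n$. For $j=h_a-1$ we obtain $\sigma T_a(z_{h_a})\in A_n\cap\Delta_\tau$, whence $H^{n+1}(y)\in A_{n+1}$. This completes the induction and proves that $N=\infty$.

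Finally, let $\lambda^n$ be the vector of logarithms of the slopes of $H^n$. These vectors are bounded by (\ref{hyp}), and $\lambda^{n+1}=\mathsf{M}\lambda^n$ by (\ref{R}). If $\lambda^0$ lies in the expanding eigenspace, it must therefore vanish. Then $H^n_a=T_a+o^n_a$ for a bounded sequence of vectors $o^n$, and (\ref{E}) gives $o^{n+1}=\sigma^{-1}\mathsf{M}'o^n$. If $\tau_0\|(\mathsf{M}')^{-1}\|<1$, this forces $o^0=0$.
\end{proof}

\begin{prop}\label{prop:circuit}
Let $0<\alpha\leq 1$ and $\tau\leq\tau_0$, and suppose that
\begin{equation}\label{sigma}
\sigma\leq\tau/60,\qquad 21(4\sigma)^\alpha\leq 1/2.
\end{equation}
Then there is $\eta>0$ for which no $\eta$-circuit exists, of any depth.
\end{prop}
\begin{proof}
Here the implied constants may depend on $\sigma$ and $\tau$, but not on $\eta$, the circuit or the level. Consider an $\eta$-circuit with $\eta$ small. We define $C^{1,\alpha}$ pairs $H^n$ inductively. Let $H^0$ be $\mathbf{T}$ plus the extension of the error of $b$ given by (C2). Once $H^n$ is defined, call the level $n$ \emph{good} if
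$$
n<N,\qquad\kappa_{n+1}\leq\tau/20,\qquad\|H^n-\mathbf{T}\|_{C^1(J)}\leq\sigma\tau/1000.
$$
If $n$ is good, we define $H^{n+1}$ by the composition (\ref{word}), with $H=H^n$ and $t=t_{n+1}$, after adding the extended errors of $u_n$, $g_n$ and $d_n$ to the first map, the maps $G_{a,j}$ and the last map respectively. In the form (\ref{R}), this inserts $h_a+1$ factors that are $O(\eta)$-close to the identity in $C^{1,\alpha}$. Each $E_{a,j}$ moves points by at most $\tau/1000$. So $H^{n+1}$ is defined on $J$, and $\|H^{n+1}-\mathbf{T}\|\leq c$.

Let $m\leq N$ be the first level that is not good. Write $\omega_n$ for the larger of the $\alpha$-H\"older constants of $\log\mathrm{D}H^n_1$ and $\log\mathrm{D}H^n_2$ on $J$, and put $\lambda^n=(\log\mathrm{D}H^n_a(0))_{a=1,2}$. We claim that for all $n\leq m$:
\begin{itemize}
\item[(i)] $H^n(B_n)\subset A_n$;
\item[(ii)] $\omega_n=O(\eta)$;
\item[(iii)] $\lambda^n$ is within $O(\eta)$ of the expanding eigenspace of $\mathsf{M}$.
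\end{itemize}
These are clear for $n=0$. Suppose that $n$ is good.

Let $y\in B_{n+1}$ be within $3\sigma$ of $f\in F_a$. Read in the charts $\psi_{a,j}$ and $\varphi_{a,j}$, all the intermediate points in the computation of $H^{n+1}_a(y)$ are within
$$
3\sigma+\tau/20+21\tau/1000+O(\eta)<\tau/4
$$
of $f$. The first of them is $u_n(y)\in B_n$. By (i) at level $n$ and by (C2), the following ones lie alternately in $A_n\cap(W_{\tau/4}\cup\Delta_{\tau/4})$ and in $B_n$, and the extended maps agree there with $g_n$ and $d_n$. Hence $H^{n+1}(y)\in A_{n+1}$, which proves (i).

By the chain rule,
$$
\log\mathrm{D}H^{n+1}_a(y)=\sum_{j=0}^{h_a-1}\log\mathrm{D}H^n_{\ell(a,j)}\big(\psi_{a,j}(z_j(y))\big)+O(\eta),
$$
where the $z_j$ are the partial compositions and the last term is $O(\eta)$ in the $\alpha$-H\"older norm. Each $z_j$ is $2$-Lipschitz because $n$ is good, and each $\psi_{a,j}$ is $2\sigma$-Lipschitz. Thus
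$$
\omega_{n+1}\leq 21(4\sigma)^\alpha\omega_n+O(\eta)\leq\tfrac12\omega_n+O(\eta),
$$
which gives (ii) uniformly in $n$. The same formula now gives $\lambda^{n+1}=\mathsf{M}\lambda^n+O(\eta)$, and (iii) follows because the other eigenvalue of $\mathsf{M}$ lies in $(0,1)$.

Now suppose that $\eta$-circuits exist for a sequence $\eta\to 0$. We pass to a subsequence along which $N-m$ is constant or tends to infinity and, for each fixed $n$, the numbers $t_{m+n}$ converge and the closures of $A_{m+n}$ and $B_{m+n}$ converge in the Hausdorff metric. By (ii) and the bound $\|H^m-\mathbf{T}\|\leq c$, we may also assume that $H^m$ converges in $C^1(J)$ to an affine pair. The compact sets $W_\tau$ and $\Delta_\tau$ are disjoint, so (C1) and (i) show that the limits form an exact circuit of depth $\lim(N-m)$. Note here that if $N-m\to\infty$, then $\kappa_{m+n}\to 0$ for each $n$.

By Lemma \ref{lem:exact} and (iii), we have $N-m\to\infty$ and $H^m\to\mathbf{T}$ in $C^1(J)$. So the level $m$ is eventually good, contrary to its definition.
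\end{proof}

\section{A self-similar vector field on the torus}\label{field}

We call $p$ \emph{non-trivially recurrent} if it belongs to its own $\alpha$- and $\omega$-limit sets and is neither a singularity nor a periodic point. We use the following standard fact without further comment. If a $C^\infty$ vector field carries a compact segment of one transversal into the interior of another, then adding a small $C^{1,\alpha}$ field $Z$ changes the holonomy map by $O(\|Z\|_{1,\alpha})$ in the $C^{1,\alpha}$ norm. This is Gronwall's inequality in flow box coordinates.

We first build a \emph{gate}, which lets through only the orbits in a prescribed set. It uses the mirror symmetry of Wilson's plugs \cite{Wilson}.

\begin{lem}\label{lem:gate}
Let $O\subset J$ be a finite, possibly empty, union of open intervals with disjoint closures. There is a $C^\infty$ vector field $V$ on a rectangle $[0,\Lambda]\times[-3,4]$ with coordinates $(\zeta,x)$, equal to $\partial_\zeta$ near the boundary, with the following properties.
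\begin{itemize}
\item[(a)] For $x\in O$, the orbit entering at $(0,x)$ leaves at $(\Lambda,x)$.
\item[(b)] Let $\rho>0$, and let $Y$ be a $C^1$ vector field sufficiently $C^0$-close to $V$. An orbit of $Y$ entering at $(0,x)$ with $x\in J$ either stays in the rectangle forever, or leaves at a point $(\Lambda,x')$. In the second case $|x'-x|<\rho$ and $x\in O^{(\rho)}$.
\end{itemize}
\end{lem}
\begin{proof}
We begin by blocking one interval. Take a non-decreasing $C^\infty$ function $q$ with $q=1$ on $[1/4,\infty)$, $q(1/9)=0$ and $q'(1/9)>0$. On $[-1,1]^2$, let $V$ be the gradient of $\Psi(\zeta,x)=\zeta\,q(\zeta^2+x^2)$. It equals $\partial_\zeta$ outside the disc of radius $1/2$, and the reflection $\zeta\mapsto-\zeta$ reverses its flow. Outside the closed disc $D$ of radius $1/3$ we have $\dot\zeta=q+2\zeta^2q'>0$. The only singularities on $\partial D$ are the hyperbolic saddles $(0,\pm1/3)$.

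Let $D^-$ and $D^+$ be the open left and right halves of $D$. The function $\Psi$ is positive on $D^-$ and vanishes on its boundary. So $D^-$ is exhausted by the compact sets $D^-\cap\{\Psi\geq v\}$, with $v>0$ a regular value, and each of these traps forward orbits of all vector fields $C^0$-close to $V$. By symmetry, $D^+$ is exhausted by sets that trap backward orbits.

Each of the two saddles has one stable separatrix coming from the left side of the square, say from $(-1,\pm x_0)$. An orbit entering at $(-1,x)$ with $|x|<x_0$ falls into $D^-$. If $|x|>x_0$, it crosses $\zeta=0$ outside $D$, and by symmetry it leaves at $(1,x)$. Every point of the axis $x=0$ flows either forwards into $D^-$ or backwards into $D^+$.

Let $Y_i\to V$ uniformly, and consider orbits of $Y_i$ that enter at $(-1,x_i)$, with $|x_i|\leq 3/4$, and leave the square. They are confined by the nearly horizontal orbits through $(-1,\pm7/8)$, so they leave at points $(1,x_i')$. Suppose that $x_i\to x$ and $x_i'\to x'$. For large $i$ these arcs avoid any given trapping set. Hence $|x|,|x'|\geq x_0$, and the arcs eventually avoid the axis, so $x$ and $x'$ have the same sign. If $|x|>x_0$ or $|x'|>x_0$, then $x=x'$ by continuous dependence, in forward or backward time. Otherwise $|x|=|x'|=x_0$, and again $x=x'$. Orbits entering with $|x_i|>3/4$ stay where $V=\partial_\zeta$.

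Now write $[-2,3]\setminus O$ as a finite union of closed intervals of length at most $x_0$, whose interiors cover its interior. For each one, take a translated and rescaled copy of the above field that blocks exactly this interval, and place the copies one after another. Then (a) holds. By the previous paragraph, a limit of perturbed crossing orbits keeps its coordinate $x$ from one copy to the next, and $x$ is interior to none of the intervals. So $x\in\overline{O}$, and (b) follows by compactness.
\end{proof}

We now fix $k\geq 1$ and $0<\alpha\leq 1$, put $r=k+\alpha$, and construct $X$.

\medskip
\emph{The staircase.} Let $\Gamma:[0,L]\to\mathbb{R}^2$ be a $C^\infty$ staircase with rounded corners, parametrised by arc length, running from $(1,1)$ to $(\frac12,\frac12)$. We take both coordinates to be non-increasing along $\Gamma$. We require that $\Gamma$ begins and ends with a horizontal segment, and that it has at least $k+1$ horizontal and $k+1$ vertical segments, on distinct lines. Let $\nu(s)$ be a unit normal. For a polynomial vector field $P$ of degree at most $k$, let $|P|$ be the largest absolute value of its coefficients, and define its \emph{drift} by
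$$
D_P(s)=\int_0^s\langle P(\Gamma(s')),\nu(s')\rangle\,ds'.
$$
Mark $k+2$ points in the interior of each straight segment, and let $s_0<s_1<\cdots$ be their parameters.

Suppose that all the values $D_P(s_i)$ are equal. On each segment $D_P$ is a polynomial of degree at most $k+1$, so it is constant there. Thus the second component of $P$ vanishes on $k+1$ horizontal lines and the first vanishes on $k+1$ vertical lines, and so $P=0$. Hence there is $C_0\geq 1$ such that, for all $P$,
\begin{equation}\label{drift}
\max_s|D_P(s)|\leq C_0|P|,\qquad |P|\leq C_0\max_i|D_P(s_i)-D_P(s_0)|.
\end{equation}
We choose $\tau\leq\tau_0$ with
\begin{equation}\label{tau}
2^{r+1}C_0^2\,\tau\leq c/4,
\end{equation}
then $\sigma$ satisfying (\ref{sigma}), and then $\eta$ as in Proposition \ref{prop:circuit}.

\medskip
\emph{The tube.} For a small $w>0$, to be fixed later, consider
$$
\mathcal{N}=\{\Gamma(s)+w\xi\,\nu(s):0\leq s\leq L,\ |\xi|\leq 20\}\subset[\tfrac12,1]\times\mathbb{R}.
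$$
Let $\chi$ be a $C^\infty$ function supported in $(-14,14)$, equal to $1$ on $[6,13]$ and to $-1$ on $[-13,-6]$. We start with the vector field $\chi(\xi)\partial_s$ on $\mathcal{N}$. It has an \emph{inbound lane} with transverse coordinate $x=10-\xi\in[-3,4]$, and an \emph{outbound lane} with transverse coordinate $y=10+\xi\in[-3,4]$.

We modify this field in finitely many rectangles of size $O(w)$, lying along the straight segments. In the coordinates $(\zeta,\xi)$, where $\zeta=s/w+\mathrm{const}$, and with time rescaled by $w$, each modification is a fixed $C^\infty$ vector field that does not depend on $w$.

At each $s_i$ we place in the inbound lane a \emph{test gate}, with $O=\mathrm{int}\,T(F)^{(\tau/2)}$. Near the end $s=L$, within a length $O(w)$, we place three things in this order: a cross-section $\Sigma$ of the tube; a \emph{comb gate} in the inbound lane, with $O=\mathrm{int}(W_{\tau/2}\cup\Delta_{\tau/2})$; and a \emph{junction}, which ends at $s=L$.

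The junction occupies the full width of the tube. Its vector field vanishes near $|\xi|=20$, equals $\chi(\xi)\partial_s$ near its first side, and equals $2^{-r}\chi(2\xi)\partial_s$ near its last side. On the last side we use the lane coordinates $x'=10-2\xi$ and $y'=10+2\xi$. Inside the junction are flow boxes with the following holonomy maps:
\begin{itemize}
\item from $x\in\Delta_c$ across to $x'=x/\sigma$;
\item from $x\in W_c$ back to the outbound lane on the first side, at $y=G(x)$;
\item from $y'\in J$ across to $y=\sigma y'$.
\end{itemize}
By Lemma \ref{lem:order}, the boxes of the second kind can be drawn as nested U-turns, with those of the first kind on one side of them and that of the third kind on the other. So all the boxes can be taken disjoint, and a $C^\infty$ field with these properties exists. Let $V$ be the resulting vector field on $\mathcal{N}$.

\medskip
\emph{The vector field.} On the rectangle $Q=[-1,1]\times[-2,2]$ define
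$$
X(z)=2^{-nr}V(2^nz)\qquad\text{for } z\in 2^{-n}\mathcal{N},\ n\geq 0,
$$
and $X=0$ elsewhere. We call $2^{-n}\mathcal{N}$ the tube of \emph{level} $n$, and give it the coordinates of $\mathcal{N}$. The junctions make consecutive tubes fit together smoothly. So $X$ is $C^\infty$ away from the origin, and
\begin{equation}\label{scaling}
|\mathrm{D}^jX(z)|\leq C_j|z|^{r-j}\qquad\text{for all } j\geq 0.
\end{equation}
In particular, $X$ is $C^{k,\alpha}$.

The two lanes of level $0$ meet the right side of $Q$. There we attach two flow boxes, which we call \emph{bands}. The first leads from $y\in[-2c,\gamma-10c]$ to $x=T_1(y)$, and the second from $y\in[\gamma-2c,1-10c]$ to $x=T_2(y)$. Their four ends are disjoint. Since $x$ and $y$ run in opposite directions along $\partial Q$, the bands are untwisted and their ends occur in the order $1,2,1,2$. So $Q$ and the bands form a torus with a disc removed, which we denote by $\mathcal{S}$. We embed $\mathcal{S}$ in $\mathbb{T}^2$ and extend $X$ smoothly.

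A crossing of the section $2^{-n}\Sigma$ is called an \emph{arrival} at level $n$ if it is in the inbound lane, and a \emph{departure} from level $n$ if it is in the outbound lane.

\begin{lem}\label{lem:recurrent}
There is a departure point $p$ of level $0$, with coordinate in $F^{(2\sigma)}$, such that both limit sets of $p$ contain $p$ and the origin.
\end{lem}
\begin{proof}
Consider the following equation for a function $e:[0,1)\to\mathbb{R}$:
$$
e(T^j(\delta\vartheta))=\psi_{a,j}(e(\vartheta)),\qquad\vartheta\in I_a,\quad 0\leq j<h_a.
$$
Since the floors partition $[0,1)$, the right side defines a contraction on the space of bounded functions. It preserves the class of step functions, and also the condition $e(I_a)\subset F_a^{(2\sigma)}$, by (\ref{near}). So the equation has a solution $e$ that satisfies this condition and is continuous outside a countable set.

Define $e^-(T\vartheta)=T_a(e(\vartheta))$ for $\vartheta\in I_a$. Then $e^-(T^{j+1}(\delta\vartheta))=\varphi_{a,j}(e(\vartheta))$. The values of $e^-$ lie in $T(F)^{(2\sigma)}$ and in $W_{2\sigma}\cup\Delta_{2\sigma}$, so they pass all the gates. Moreover
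$$
G(e^-(\vartheta))=e(\vartheta)\ \text{ if }\vartheta\geq\delta,\qquad e^-(\delta\vartheta)=\sigma e^-(\vartheta),\qquad e(\delta\vartheta)=\sigma e(\vartheta).
$$
Suppose that $T\vartheta\in[\delta^{n+1},\delta^n)$. The orbit departing from level $0$ at $e(\vartheta)$ arrives at level $0$ at $e^-(T\vartheta)$. By these identities it goes in as far as level $n$, turns there, and next departs from level $0$ at $e(T\vartheta)$. We take for $p$ the departure point $e(\vartheta)$, where $\vartheta$ is a continuity point of $e$ outside the $T$-orbit of $0$. Both half-orbits of $\vartheta$ are dense in $[0,1)$, and the lemma follows.
\end{proof}

Now let $Y=X+Z$ with $\|Z\|_{k,\alpha}<\epsilon$. Once $w$ is given, we take $\epsilon\leq w^2$ so small that the holonomy maps of the bands, on $F^{(c)}$, change by at most $w$ in $C^{1,\alpha}$. In the rest of this section, $O(\cdot)$ and $o(1)$ refer to the limit $w\to 0$, uniformly in $Z$ and in the level.

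Let $P$ be the Taylor polynomial of $Z$ of degree $k$ at the origin, and put
$$
Z_n(z)=2^{nr}Z(2^{-n}z),\qquad P_n(z)=2^{nr}P(2^{-n}z).
$$
The orbits of $Y$ in the tube of level $n$ are rescaled orbits of $V+Z_n$ in $\mathcal{N}$. The H\"older constant of the $k$th derivative is unchanged by this rescaling, so Taylor's theorem gives
\begin{equation}\label{taylor}
\|Z_n-P_n\|_{C^{k,\alpha}(Q)}=O(w^2).
\end{equation}
Passing from $P_n$ to $P_{n+1}$ multiplies the coefficients of degree $j$ by $2^{r-j}$. Hence
\begin{equation}\label{growth}
|P_0|=O(w^2),\qquad 2^\alpha|P_n|\leq|P_{n+1}|\leq 2^r|P_n|.
\end{equation}

\begin{lem}\label{lem:lanes}
Suppose that $C_0|P_n|\leq cw/4$. In the rescaled coordinates of each gate and of the junction of level $n$, the perturbation is $O(w)$ in $C^{1,\alpha}$. Along any stretch $s'\leq s\leq s''$ of either lane that is free of gates and of the junction, the holonomy map of $Y$ is defined for lane coordinates in $J$, and is given by
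$$
\xi\mapsto\xi+\frac{D_{P_n}(s'')-D_{P_n}(s')}{w}+O(w),
$$
where the last term is $O(w)$ in $C^{1,\alpha}$.
\end{lem}
\begin{proof}
By (\ref{taylor}), $\|Z_n\|_{1,\alpha}=O(w)$. In a gate or junction the rescaled perturbation is $z\mapsto Z_n(z_0+wz)$, up to an isometry, which proves the first assertion. In a lane the equations of motion are
$$
\dot s=\pm1+O(w),\qquad
\dot\xi=\frac{\langle Z_n(\Gamma(s)+w\xi\nu(s)),\nu(s)\rangle}{w}=\frac{\langle P_n(\Gamma(s)),\nu(s)\rangle}{w}+O(w).
$$
By (\ref{taylor}), the remainders are $O(w)$ in $C^{1,\alpha}$ as functions of $\xi$, uniformly in $s$. The main term of $\dot\xi$ is bounded and independent of $\xi$. Its integral is at most $c/2$ by (\ref{drift}), so the orbit stays in the lane. Integrating gives the result.
\end{proof}

\begin{thm}\label{thm:A}
Let $k\geq 1$ and $0<\alpha\leq 1$. There is a vector field $X\in\mathfrak{X}^{k,\alpha}(\mathbb{T}^2)$, of class $C^\infty$ except at one point, with a non-trivially recurrent point $p$ and the following property.

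\noindent For some neighbourhood $U$ of $p$ and some $\epsilon>0$, no vector field $Y$ with $\|Y-X\|_{k,\alpha}<\epsilon$ has a closed orbit meeting $U$.
\end{thm}
\begin{proof}
Take $X$ as above and $p$ from Lemma \ref{lem:recurrent}. Let $U$ be a small flow box around $p$ in the outbound lane. After reducing $\epsilon$, every orbit of $Y$ that meets $U$ departs from level $0$ at a point of $F^{(3\sigma)}$. Suppose that such an orbit is closed, so that it cannot stay in a gate forever. We show that it yields an $\eta$-circuit, provided that $w$ was chosen small enough.

Call the level $n$ \emph{quiet} if $|P_n|\leq 2C_0\tau w$. By (\ref{growth}), level $0$ is quiet, and so is every level that precedes a quiet one. If $n$ is quiet, then (\ref{tau}) and (\ref{growth}) show that Lemma \ref{lem:lanes} applies at both levels $n$ and $n+1$. Put $t_n=D_{P_n}(L)/w$. The gates and the junction have total length $O(w)$, so leaving them out changes $D_{P_n}/w$ by $O(w)$ at these levels. We follow the orbit forwards from one section to the next. There are four cases.

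\emph{A departure from level $0$ at $y\in F^{(3\sigma)}$.} Here $D_{P_0}/w=O(w)$. The orbit runs along the outbound lane, a band and the inbound lane. It passes the test gates, since $3\sigma\leq\tau/20$, and arrives at level $0$ at $\mathbf{T}(y)+O(w)$.

\emph{A departure from a quiet level $n+1$ at $y\in F^{(3\sigma)}$.} The orbit runs along the outbound lane and through the junction of level $n$. It departs from level $n$ at $\sigma(y+t_{n+1})+O(w)$, which is within $3\sigma$ of $0\in F$.

In the remaining two cases the orbit arrives at a quiet level $n$ at some $x\in J$. It must cross the comb gate, so $x\in W_\tau\cup\Delta_\tau$ by Lemma \ref{lem:gate}.

\emph{An arrival at $x\in W_\tau$.} The orbit turns in the junction and departs from level $n$ at $G(x)+o(1)$. This point lies in $F^{(3\sigma)}$ by (\ref{near}).

\emph{An arrival at $x\in\Delta_\tau$.} The orbit enters the tube of level $n+1$ at $x/\sigma+o(1)$, where $x/\sigma$ is within $\tau$ of some $f\in T(F)$. By Lemmas \ref{lem:gate} and \ref{lem:lanes}, applied alternately, its coordinate at arc length $s$, outside the gates, is
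\begin{equation}\label{position}
x/\sigma-D_{P_{n+1}}(s)/w+o(1).
\end{equation}
Since $|D_{P_{n+1}}|\leq cw/4$, this stays within $c$ of $f$. At each test gate it must be within $\tau/2+o(1)$ of the set $T(F)$, and hence of the same point $f$. Therefore $|D_{P_{n+1}}(s_i)-D_{P_{n+1}}(s_0)|\leq 2\tau w$ for all $i$. By (\ref{drift}), \emph{the level $n+1$ is quiet}. The orbit arrives there at $x/\sigma-t_{n+1}+o(1)\in J$.

By induction, the whole forward orbit is a succession of these four kinds of step, and it visits only quiet levels. It visits only finitely many of them. Indeed, if all levels are quiet then $P=0$ by (\ref{growth}), so the origin is a singularity of $Y$, and a closed orbit stays away from it.

Let $N$ be the deepest level visited. Let $A_n$ and $B_n$ be the sets of coordinates of the arrivals and departures at level $n$; they are non-empty for $n\leq N$. The four cases define the maps $b$, $u_n$, $g_n$ and $d_n$, and they give (C1) when $w$ is small. Since $N$ is quiet, (\ref{drift}), (\ref{tau}) and (\ref{growth}) give
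\begin{equation}\label{kappa}
\max_s|D_{P_n}(s)|/w\leq 2C_0^2\tau\,2^{-\alpha(N-n)}\leq\kappa_n\qquad(n\leq N).
\end{equation}
In particular $|t_n|\leq\kappa_n$.

To check (C2), consider all the orbits of $Y$ that depart from $F^{(3\sigma)}$, or arrive in $W_{\tau/4}$, or, when $n<N$ and $\kappa_{n+1}\leq\tau/20$, arrive at level $n$ in $\Delta_{\tau/4}$. During their next step they enter each gate inside a fixed compact subset of its open set $O$. In the last case this follows from Lemma \ref{lem:lanes} and (\ref{kappa}), which keep them within $\tau/3$ of $T(F)$. So each step is a composition of a fixed number of holonomy maps, each $O(w)$-close in $C^{1,\alpha}$ to its affine model. The errors are therefore $O(w)$ in $C^{1,\alpha}$ on fixed finite unions of intervals, and they extend to $\mathbb{R}$ with norm $O(w)$. Thus (C2) holds for small $w$.

We have obtained an $\eta$-circuit, contrary to Proposition \ref{prop:circuit}. So no closed orbit of $Y$ meets $U$. Taking $Y=X$ shows that $p$ is not periodic, and it is non-trivially recurrent by Lemma \ref{lem:recurrent}.
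\end{proof}

\section{Closing Lemma results}\label{closing}

To pass to higher dimensions we make the torus strongly attracting. The next lemma is a case of the persistence of normally hyperbolic manifolds \cite{HPS}. We include the proof, by Perron's method, because we need the bound in the H\"older norm. Let $\mathbb{D}$ be the closed unit ball of $\mathbb{R}^d$, $d\geq 1$.

\begin{lem}\label{lem:graph}
Let $X\in\mathfrak{X}^{k,\alpha}(\mathbb{T}^2)$. There are $K,C>0$ with the following property. If $Z=(Z^1,Z^2)$ is a sufficiently small $C^{k,\alpha}$ vector field on $\mathbb{T}^2\times\mathbb{D}$, then there is $Y\in\mathfrak{X}^{k,\alpha}(\mathbb{T}^2)$ with $\|Y-X\|_{k,\alpha}\leq C\|Z\|_{k,\alpha}$ such that every closed orbit of
$$
\dot z=X(z)+Z^1(z,v),\qquad\dot v=-Kv+Z^2(z,v)
$$
projects to a closed orbit of $Y$.
\end{lem}
\begin{proof}
Let $\mathcal{B}$ be the set of maps $\phi:\mathbb{T}^2\to\mathbb{D}$ with $\|\phi\|_{k,\alpha}\leq 1$. It is convex, and compact in the uniform topology. For $\phi\in\mathcal{B}$, the maps $Z^i_\phi(z)=Z^i(z,\phi(z))$ satisfy $\|Z^i_\phi\|_{k,\alpha}\leq C\|Z\|_{k,\alpha}$. Let $\Phi_\phi^t$ be the flow of $X+Z^1_\phi$. For $|t|\leq 1$, composition with $\Phi_\phi^t$ is a bounded operator on $C^{k,\alpha}$, uniformly in $\phi$ and in small $Z$. So for all $t$ its norm is at most $C'e^{K_0|t|}$, where $C'$ and $K_0$ depend only on $X$. Put $K=K_0+1$ and
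$$
\mathcal{T}\phi=\int_0^\infty e^{-Kt}\,Z^2_\phi\circ\Phi_\phi^{-t}\,dt.
$$
For small $Z$, the operator $\mathcal{T}$ maps $\mathcal{B}$ into itself, and it is continuous in the uniform topology by dominated convergence. By Schauder's theorem it has a fixed point $\phi$. The graph of $\phi$ is invariant, by variation of constants, and the flow on it projects to that of $Y=X+Z^1_\phi$.

Along any orbit, $\omega=v-\phi(z)$ satisfies
$$
\dot\omega=-K\omega+\big(Z^2(z,v)-Z^2_\phi(z)\big)-\mathrm{D}\phi(z)\big(Z^1(z,v)-Z^1_\phi(z)\big).
$$
The last two terms are $O(\|Z\|_{C^1}|\omega|)$, so $\omega$ decays exponentially. Hence every closed orbit lies on the graph.
\end{proof}

\begin{thm}\label{thm:B}
Let $r>1$ be a non-integer and let $M$ be a closed connected manifold of positive dimension.

\noindent Then the $C^r$ Closing Lemma is false on $M$, unless $M$ is the circle, the $2$-sphere, the projective plane or the Klein bottle, where there are no non-trivially recurrent points.
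\end{thm}
\begin{proof}
The absence of non-trivial recurrence is clear on the circle. It follows from the Poincar\'e--Bendixson theorem on the sphere and the projective plane, and is a theorem of Markley \cite{Markley} on the Klein bottle.

Every other closed surface contains a torus with a disc removed. The proof of Theorem \ref{thm:A} uses only the restrictions of $X$ and $Y$ to $\mathcal{S}$, so it applies on any such surface.

If $\dim M=d+2\geq 3$, we embed $\mathbb{T}^2\times\mathbb{D}$ in a coordinate ball. We put on it the vector field $(X(z),-Kv)$, with $X$ from Theorem \ref{thm:A}, and extend this to $M$. The point $(p,0)$ is non-trivially recurrent. For a small perturbation the set $\mathbb{T}^2\times\mathbb{D}$ is forward invariant, so it contains every closed orbit that meets $U\times\mathbb{D}$. By Lemma \ref{lem:graph} and Theorem \ref{thm:A}, there is no such orbit.
\end{proof}

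The exponent $k+\alpha$ is the exact threshold for closing the orbit that we have constructed. Fix a $C^\infty$ function $\beta:\mathbb{R}^2\to[0,1]$ that vanishes for $|z|\leq 1$ and equals $1$ for $|z|\geq 2$.

\begin{prop}\label{prop:below}
Let $X$ and $p$ be as constructed in Section \ref{field}, and let $1\leq s<k+\alpha$. Then there are $C^\infty$ vector fields, arbitrarily $C^s$-close to $X$, with a closed orbit through $p$.
\end{prop}
\begin{proof}
For small $\rho$, the field $X_\rho(z)=\beta(z/\rho)X(z)$ is $C^\infty$, and (\ref{scaling}) gives $\|X_\rho-X\|_{C^s}=O(\rho^{k+\alpha-s})$. By Sard's theorem there is a circle around the origin, of radius less than $\rho$, that is transverse to the orbit of $p$. By Lemma \ref{lem:recurrent}, the orbit meets this circle in both forward and backward time. Take the arc of orbit through $p$ between the first such intersections, and complete it inside the circle to a smooth simple closed curve. Along this curve $X_\rho$ is a non-negative multiple of the unit tangent. If $Z$ is a $C^\infty$ extension of the unit tangent, then the curve is a closed orbit of $X_\rho+tZ$ for every $t>0$.
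\end{proof}

\begin{thm}\label{thm:C}
Let $r\geq 2$ be an integer. There are a point $p\in\mathbb{T}^2$, a neighbourhood $U$ of $p$ and $\epsilon>0$ such that the following hold.
\begin{itemize}
\item[(a)] The point $p$ is non-trivially recurrent for a $C^{r-1}$ vector field $X$ which, away from one point, is $C^\infty$ with bounded derivatives of order $r$. Its orbit can be closed by arbitrarily $C^s$-small perturbations for every $s<r$. However, if $Z$ is a $C^r$ vector field with $\|Z\|_{C^r}<\epsilon$, then no closed orbit of $X+Z$ meets $U$.
\item[(b)] There is a $C^r$-bounded sequence of $C^\infty$ vector fields $X_n$, all equal to $X$ on $U$, such that the $X_n$-orbit of $p$ leaves $U$ and returns at a distance from $p$ tending to zero. However, if $\|Y-X_n\|_{C^r}<\epsilon$, then no closed orbit of $Y$ meets $U$.
\end{itemize}
\end{thm}
\begin{proof}
Take $k=r-1$ and $\alpha=1$. The $C^r$ norm dominates the $C^{r-1,1}$ norm up to a constant. So (a) follows from (\ref{scaling}), Theorem \ref{thm:A} and Proposition \ref{prop:below}.

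For (b), consider the gate with $O=\emptyset$. By lengthening rectangles we may assume that it has the same size as the comb gate, and we choose $w$ so small that it traps all incoming orbits under the perturbations of Lemma \ref{lem:lanes}. Let $X_n$ be obtained from $X$ by substituting this gate for the comb gate of level $n$, and multiplying by $\beta(2^{n+4}z)$. The cut-off does not affect the levels $0,\ldots,n$. The fields $X_n$ are $C^\infty$, and they are bounded in $C^r$ by (\ref{scaling}). Every compact arc of the $X$-orbit of $p$ is an arc of its $X_n$-orbit for large $n$, which gives the close returns. Finally, the proof of Theorem \ref{thm:A} applies to $Y=X_n+Z$ with the same constants: a closed orbit meeting $U$ would yield an $\eta$-circuit of depth less than $n$.
\end{proof}

\begin{rem}
Our vector field has size comparable to $|z|^{k+\alpha}$ along the channel, so it is not a $C^{k,\alpha}$ limit of $C^\infty$ vector fields. This is what keeps the combs robust at all levels. If $r$ is an integer and one slows the flow near the origin so as to make the field $C^r$, then its $r$-jet vanishes there, and the proof of Proposition \ref{prop:below} closes the orbit in $C^r$. A counterexample on the torus for integer $r$, if one exists, therefore needs a different mechanism.
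\end{rem}

\begin{thebibliography}{99}

\bibitem{AnosovZhuzhoma} D. V. Anosov and E. V. Zhuzhoma, \emph{Closing lemmas}, Differential Equations \textbf{48} (2012), 1653--1699.

\bibitem{AsaokaIrie} M. Asaoka and K. Irie, \emph{A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces}, Geom. Funct. Anal. \textbf{26} (2016), 1245--1254.

\bibitem{Carroll} C. R. Carroll, \emph{Rokhlin towers and $C^r$ closing for flows on $T^2$}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 683--706.

\bibitem{FHT} E. de Faria, P. Hazard and C. Tresser, \emph{Genericity of infinite entropy for maps with low regularity}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021), 601--664.

\bibitem{GanShi} S. Gan and Y. Shi, \emph{$C^r$-Closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle}, arXiv:2004.06855.

\bibitem{GutierrezTorus} C. Gutierrez, \emph{On the $C^r$-closing lemma for flows on the torus $T^2$}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 45--56.

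\bibitem{GutierrezCounterexample} C. Gutierrez, \emph{A counter-example to a $C^2$ closing lemma}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 509--530.

\bibitem{GutierrezSurfaces} C. Gutierrez, \emph{On $C^r$-closing for flows on 2-manifolds}, Nonlinearity \textbf{13} (2000), 1883--1888.

\bibitem{GutierrezPires} C. Gutierrez and B. Pires, \emph{On $C^r$-closing for flows on orientable and non-orientable 2-manifolds}, arXiv:math/0612335.

\bibitem{Herman} M. R. Herman, \emph{Exemples de flots hamiltoniens dont aucune perturbation en topologie $C^\infty$ n'a d'orbites p\'eriodiques sur un ouvert de surfaces d'\'energies}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{312} (1991), 989--994.

\bibitem{HPS} M. W. Hirsch, C. C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Mathematics \textbf{583}, Springer, 1977.

\bibitem{Lloyd} S. Lloyd, \emph{On the Closing Lemma problem for vector fields of bounded type on the torus}, arXiv:0811.1089; published as \emph{On the Closing Lemma problem for the torus}, Discrete Contin. Dyn. Syst. \textbf{25} (2009), 951--962.

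\bibitem{Markley} N. G. Markley, \emph{The Poincar\'e--Bendixson theorem for the Klein bottle}, Trans. Amer. Math. Soc. \textbf{135} (1969), 159--165.

\bibitem{Pugh} C. C. Pugh, \emph{The closing lemma}, Amer. J. Math. \textbf{89} (1967), 956--1009.

\bibitem{Smale} S. Smale, \emph{Mathematical problems for the next century}, Math. Intelligencer \textbf{20} (1998), no. 2, 7--15.

\bibitem{Wilson} F. W. Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. (2) \textbf{84} (1966), 529--536.

\end{thebibliography}

\end{document}
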